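\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[A stable equilibrium in a solenoidal force field]
{A stable isolated equilibrium in a solenoidal force field}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A force field that is both potential and divergence-free has no stable equilibria, by Earnshaw's theorem. Kozlov's conjecture asserts that an isolated equilibrium in a divergence-free force field is unstable even if the field is not potential. We disprove this conjecture for $C^\infty$ fields. We construct a divergence-free field on the plane, of any prescribed Gevrey order greater than one, whose only zero is a Lyapunov stable equilibrium. This gives counterexamples for every smooth kinetic energy with two degrees of freedom, and in every Euclidean space of even dimension. No conserved quantity is used. The particle is confined by closed hypersurfaces made of invariant two-tori, which persist under all small time-reversible perturbations. To produce them, we show that every volume- and orientation-preserving diffeomorphism of the space of trajectories in a uniform field can be approximated by scattering on a divergence-free field without zeros.
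\end{abstract}

\maketitle

\section{Introduction}

{\em Earnshaw's theorem} \cite{Earnshaw} states that a charge cannot be held in stable equilibrium by an electrostatic field. The familiar argument is that the force has zero flux through a small sphere, so it cannot point inwards everywhere on the sphere. This excludes a restoring force, but it does not prove Lyapunov instability of a degenerate equilibrium. For harmonic potentials, instability was established by Kozlov \cite{K82}; see also \cite{Rauch}, and \cite{AR} for conductors and dielectrics.

The flux argument needs only the condition $\operatorname{div} F = 0$, and it has also been applied to forces without a potential. A well-known instance is the optical Earnshaw theorem of Ashkin and Gordon \cite{AG}. The corresponding dynamical statement was considered by Kozlov in \cite{K23}, and we call it {\em Kozlov's conjecture}: an isolated equilibrium of a mechanical system in a solenoidal force field is unstable. It is proved in \cite{K23} under additional general position conditions, by constructing trajectories that leave the equilibrium asymptotically. To our knowledge, no counterexample has been found in any dimension.

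Several neighboring instability problems have smooth counterexamples. The converse of the Lagrange--Dirichlet theorem fails for smooth potentials \cite{Laloy,Painleve}, in contrast with the results for analytic potentials in \cite{Palamodov} and in the recent preprint \cite{Definable}. Kozlov and Treschev \cite{KT} constructed a smooth volume-preserving first-order system in $\R^3$ with a stable isolated equilibrium. Enciso and Peralta-Salas \cite{EP} recently found a smooth magnetic field with an isolated zero at which a resting charge is stable. As in \cite{EP,KT,Painleve}, we place barriers at a sequence of scales tending to zero. In the mechanical examples just cited, the barriers come from conservation of energy or angular momentum. A general solenoidal force conserves neither.

{\em Reversibility in time} is still available, and the KAM theory of reversible systems \cite{Moser,Sevryuk} provides invariant tori. With two degrees of freedom, the tori with a fixed ratio of frequencies form one-parameter families, and such a family can divide the phase space. This mechanism is known from the stability theory of elliptic equilibria of reversible systems; see Matveev \cite{Matveev}. That theory does not apply here. At a stable equilibrium of $\ddot q = F(q)$, the eigenvalues of $DF$ are real and nonpositive. If their sum is zero, they all vanish, and there are no linear oscillations to perturb.

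We show that {\em a smooth solenoidal force field on the plane can have a stable isolated equilibrium}. The new ingredient is a way to prescribe a transition map of the flow while keeping the force solenoidal and creating no zeros. A uniform field collects the trajectories that leave a neighborhood of the origin into a beam. The beam crosses a sequence of shear layers and is then turned back. The layers can be chosen so that the transition map is close to an integrable twist map. The resulting trap survives small perturbations, so a smaller and much weaker copy of it can be placed at its center, and this can be repeated indefinitely.

The results are stated in Section \ref{sec-main}. Section \ref{sec-prelim} contains a persistence lemma for tori and an approximation lemma for shear layers. The trap is built in Section \ref{sec-trap}, and its copies are assembled in Section \ref{sec-stability}. Section \ref{sec-conclusion} records the cases that remain open.

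\section{Main results}
\label{sec-main}

A mechanical system with kinetic energy $\frac12 g_{ij}(q)\dot q^i\dot q^j$ and positional force $F$ obeys the equations
\begin{equation}
\label{newton}
\ddot q^i + \Gamma^i_{jk}(q)\,\dot q^j \dot q^k = F^i(q),
\end{equation}
where $\Gamma^i_{jk}$ are the Christoffel symbols of the Riemannian metric $g$. The force is {\em solenoidal} if $\partial_i(\sqrt{\det g}\,F^i) = 0$. A zero $q_0$ of $F$ is a {\em stable} equilibrium if all solutions that start sufficiently close to $(q_0,0)$ stay in any prescribed neighborhood of $(q_0,0)$ in the phase space. Smooth always means $C^\infty$.

On the plane we write $q = (x,y)$ and $\e = (1,0)$. The closed disc of radius $R$ about the origin is denoted by $D_R$. A {\em stream function} $\psi$ defines the divergence-free field $(\partial_y\psi,-\partial_x\psi)$. In particular, $\psi = y$ defines the uniform field $\e$. By a solution for $\psi$ we mean a solution of $\ddot q = (\partial_y\psi,-\partial_x\psi)$.

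We also need the larger class of {\em reversible} equations
\begin{equation}
\label{reversible}
\ddot q = f(q,\dot q), \qquad f(q,-v) = f(q,v).
\end{equation}
The involution $\mathcal R(q,v) = (q,-v)$ maps each trajectory of (\ref{reversible}) to a trajectory traversed in the opposite direction.

The first theorem provides a trap for slow particles that is robust within this class.

\begin{theorem}
\label{theorem-trap}
There exist a smooth divergence-free field $H$ on $\R^2$, numbers $\delta \in (0,1)$, $V>0$, $\epsilon_0>0$, and an open neighborhood $\mathcal N$ of $H$ in $C^\infty(D_1\times D_V,\R^2)$ with the following properties.
\begin{itemize}
\item[(i)] $H = 0$ near $D_\delta$, and $H = \e$ outside a compact subset of the interior of $D_1$. The first component of $H$ is nonnegative in a neighborhood of the zero set of $H$.
\item[(ii)] If $f \in \mathcal N$ is even in $v$, then every solution of (\ref{reversible}) with $|q(0)| + |\dot q(0)| < \epsilon_0$ exists and stays in $D_1\times D_V$ for all $t\in\R$.
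\end{itemize}
\end{theorem}

The second theorem is the counterexample. To state its regularity, we use the Gevrey norm
$$
\|F\|_\kappa := \sup_{\alpha}\frac{\|\partial^\alpha F\|_{L^\infty}}{(|\alpha|!)^{\kappa}}, \qquad \kappa>1 .
$$

\begin{theorem}
\label{theorem-main}
For every $\kappa>1$ there exists a smooth divergence-free field $F$ on $\R^2$ with $\|F\|_\kappa<\infty$ such that $F = \e$ outside $D_1$, the origin is the only zero of $F$, and the origin is a stable equilibrium of $\ddot q = F(q)$. Moreover, the origin is a stable equilibrium of (\ref{newton}) for any smooth coefficients $\Gamma^i_{jk}$ defined near the origin.
\end{theorem}

\begin{corollary}
\label{corollary-main}
\begin{itemize}
\item[(a)] Near any point of any smooth Riemannian surface, there is a smooth solenoidal force for which this point is a stable isolated equilibrium.
\item[(b)] For every even $n\ge2$, there is a smooth solenoidal force in the Euclidean space $\R^n$ whose only zero is a stable equilibrium.
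\item[(c)] Near the unit circle $S$ in the Euclidean space $\R^3$, there is a smooth solenoidal force with zero set $S$ such that the set $S\times\{0\}$ is Lyapunov stable.
\end{itemize}
\end{corollary}

\begin{remark}
Parts (a) and (b) disprove Kozlov's conjecture in the smooth class. Stability and reversibility also exclude nonconstant solutions that tend to the equilibrium in either direction of time. Hence the asymptotic trajectories found in \cite{K23} under general position conditions need not exist without them.
\end{remark}

\begin{remark}
The field constructed for Theorem \ref{theorem-main} has zero Taylor series at the origin. Our results do not decide the conjecture for real-analytic fields, or for isolated equilibria in odd dimensions $n\ge3$.
\end{remark}

\section{Persistence and approximation lemmas}
\label{sec-prelim}

\subsection{Persistence of symmetric tori}

Let $\T = \R/2\pi\mathbb Z$ and $\omega = \pi\sqrt2$. On $A := \T^2\times[3,5]$ consider the twist map
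\begin{equation}
\label{twist}
W_0(\theta,\varphi,r) = (\theta+\omega+r-4,\ \varphi,\ r).
\end{equation}
On $\T^2$ define
$$
T(\theta,\varphi) = (\theta+\omega,\varphi), \quad
J(\theta,\varphi) = (-\theta,\varphi), \quad
K_0(\theta,\varphi) = (\theta,\varphi,4).
$$
Let $\mathcal S$ be the space of all $u\in C^\infty(\T^2,\R^3)$ such that $u_1$ is odd in $\theta$ and $u_2,u_3$ are even in $\theta$. A map $K = K_0+u$ with $u\in\mathcal S$ is called a {\em symmetric torus}.

The next lemma is a version of the reversible KAM theorem \cite{Moser,Sevryuk} for half of a return map. We include a proof, because we need it in the smooth class and globally in $\varphi$. No symmetry is required of the perturbation.

\begin{lemma}
\label{lem-tori}
For every $\epsilon>0$ there is a neighborhood of zero in $C^\infty(A,\R^3)$ such that, for every $w$ in it, the map $W = W_0+w$ admits symmetric tori $K$ and $\hat K$ with
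\begin{equation}
\label{tori}
W\circ K = \hat K\circ T, \qquad \|K-K_0\|_{C^1}+\|\hat K-K_0\|_{C^1}<\epsilon .
\end{equation}
\end{lemma}

\begin{proof}
We use the Nash--Moser theorem with quadratic error \cite[Part III, Theorem 3.3.1]{Hamilton}, which states the following. Let $\mathcal F,\mathcal G,\mathcal H$ be tame Fr\'echet spaces, let $\mathcal U$ be an open neighborhood of $(0,0)$ in $\mathcal F\times\mathcal G$, and let $\mathcal E:\mathcal U\to\mathcal H$ be a smooth tame map with $\mathcal E(0,0)=0$. Suppose that there are smooth tame maps $\mathcal V(f,w)h$, linear in $h\in\mathcal H$, and $\mathcal Q(f,w)\{k,h\}$, bilinear in $k,h\in\mathcal H$, such that
\begin{equation}
\label{approx-inverse}
D_f\mathcal E(f,w)\,\mathcal V(f,w)h = h+\mathcal Q(f,w)\{\mathcal E(f,w),h\}.
\end{equation}
Then for every $w$ near zero there is $f$ with $(f,w)\in\mathcal U$ and $\mathcal E(f,w)=0$.

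Take $\mathcal F = \mathcal S\times\mathcal S$, $\mathcal G = C^\infty(A,\R^3)$ and $\mathcal H = C^\infty(\T^2,\R^3)$. For $K=K_0+u$ and $\hat K=K_0+\hat u$, set
$$
\mathcal E(u,\hat u,w) := W\circ K-\hat K\circ T = u+(u_3,0,0)+w\circ K-\hat u\circ T .
$$
Let $\mathcal U$ be the set where $u,\hat u,w$ are sufficiently small in $C^1$. The spaces are tame and $\mathcal E$ is smooth tame by \cite[Part II, Sections 1 and 2]{Hamilton}.

To construct $\mathcal V$, we first solve the scalar equation
\begin{equation}
\label{cohomological}
a-\hat a\circ T = k
\end{equation}
with $a,\hat a$ both even or both odd in $\theta$. The Fourier coefficients in $\theta$ with $n\neq0$ are uniquely determined:
$$
\hat a_n = \frac{\pm k_{-n}-k_n}{2i\sin n\omega}, \qquad a_n = k_n+e^{in\omega}\hat a_n,
$$
where the upper sign belongs to the even case. In the even case we put $a_0=k_0$ and $\hat a_0=0$, so every $k$ is allowed. In the odd case the $\theta$-average $\langle k\rangle$ must vanish for all $\varphi$. Since $|n\sin n\omega|$ is bounded away from zero for $n\neq0$, both solution operators lose one Sobolev derivative. Hence they are tame.

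Let $M$ be the matrix with columns $\partial_\theta K$, $\partial_\varphi K$, $(0,0,1)$, and define $\hat M$ in the same way from $\hat K$. Both matrices are close to the identity, and multiplication by either preserves $\mathcal S$. The vector
$$
b := (\hat M\circ T)^{-1}\,(\partial_rW)\circ K
$$
is close to $(1,0,1)$, so $b_1>0$ and $b_3>0$. For $\xi,\hat\xi\in\mathcal S$, the derivative of $\mathcal E$ in the direction $(M\xi,\hat M\hat\xi)$ equals
\begin{equation}
\label{derivative}
(\hat M\circ T)
\begin{pmatrix}
\xi_1+b_1\xi_3-\hat\xi_1\circ T\\
\xi_2+b_2\xi_3-\hat\xi_2\circ T\\
b_3\xi_3-\hat\xi_3\circ T
\end{pmatrix}
+\xi_1\,\partial_\theta\mathcal E+\xi_2\,\partial_\varphi\mathcal E .
\end{equation}
Given $h$, we make the column in (\ref{derivative}) equal to $\tilde h := (\hat M\circ T)^{-1}h$. By (\ref{cohomological}), there are even functions $p,\hat p,a,\hat a$ with
$$
p-\hat p\circ T = -\log b_3, \qquad a-\hat a\circ T = e^{-\hat p\circ T}\,\tilde h_3 .
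$$
Then $\xi_3 = e^p(a+c)$ and $\hat\xi_3 = e^{\hat p}(\hat a+c)$ solve the third equation for any function $c=c(\varphi)$. We choose
$$
c = \frac{\langle \tilde h_1-b_1e^pa\rangle}{\langle b_1e^p\rangle},
$$
so that $\langle \tilde h_1-b_1\xi_3\rangle=0$. The first equation is now the odd case of (\ref{cohomological}), and the second is the even case.

Define $\mathcal Vh := (M\xi,\hat M\hat\xi)$ and $\mathcal Q\{k,h\} := \xi_1\partial_\theta k+\xi_2\partial_\varphi k$. These maps are built from compositions, derivatives, smooth pointwise operations and the tame linear operators above, so they are smooth tame. Identity (\ref{approx-inverse}) follows from (\ref{derivative}).
\end{proof}

\subsection{Deflection of parabolic trajectories}

Up to a shift of time, the solutions in the uniform field $\e$ are
$$
\gamma_z(t) = \left(z_1+\tfrac12t^2,\ z_2+z_3t\right), \qquad z\in\R^3 .
$$
The parameter is recovered from the position and velocity by
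\begin{equation}
\label{parameter}
z = \left(x-\tfrac12\dot x^2,\ y-\dot x\dot y,\ \dot y\right).
\end{equation}
For each closed ball $Q\subset\R^3$, fix $R(Q)$ so large that for $z\in Q$ and $R\ge R(Q)$ the curve $\gamma_z(t)$, $t\ge0$, starts in the interior of $D_R$ and meets $\partial D_R$ exactly once. Given a stream function, let $q_z$ be the solution that has the same position and velocity as $\gamma_z$ at $t=0$.

\begin{definition}
\label{def-deflector}
A deflector outside $D_R$ is a stream function $y\circ\Phi$, where $\Phi$ is a diffeomorphism of $\R^2$ with compact support disjoint from $D_R$. For $R\ge R(Q)$, the deflector induces a map $G\in C^\infty(Q,\R^3)$ if there are a time $t_1$ and a continuous function $\tau$ on $Q$ such that for all $z\in Q$:
\begin{itemize}
\item[(a)] for $t\ge0$, the solution $q_z$ does not return to $D_R$ after leaving it;
\item[(b)] $q_z(t) = \gamma_{G(z)}(t+\tau(z))$ for $t\ge t_1$.
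\end{itemize}
A diffeomorphism $G$ of $\R^3$ is realizable if, for every $Q$ and every $R\ge R(Q)$, its restriction to $Q$ is a $C^\infty$ limit of maps induced by deflectors outside $D_R$.
\end{definition}

A deflector has no critical points, so its force field has no zeros. The last part of the next proof is the approximation by shears familiar from Anders\'en--Lempert theory \cite{Andersen,AL}; a real symplectic version is due to Turaev \cite{Turaev}.

\begin{lemma}
\label{lem-realizable}
Every diffeomorphism of $\R^3$ with Jacobian determinant one is realizable.
\end{lemma}

\begin{proof}
{\em Limits and compositions.} The set of realizable diffeomorphisms is closed under $C^\infty$ convergence on compact sets. To see that it is closed under composition, let $y\circ\Phi_1$ be a deflector outside $D_R$ that induces $G_1$ on $Q$, and let $Q_2$ be a ball containing $G_1(Q)$. Increase $t_1$ so that $t_1+\tau\ge0$. Choose $R_2\ge R(Q_2)$ such that the interior of $D_{R_2}$ contains $D_R$, the support of $\Phi_1$, and all arcs $q_z([0,t_1])$. Let $y\circ\Phi_2$ be a deflector outside $D_{R_2}$ that induces $G_2$ on $Q_2$.

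The deflector $y\circ\Phi_2\circ\Phi_1$ agrees with the first one on $D_{R_2}$ and with the second one elsewhere. Its solution $q_z$ leaves $D_{R_2}$ along $\gamma_{G_1(z)}$. From then on it follows a solution for the second deflector, which does not return to $D_{R_2}$. Thus $G_2\circ G_1$ is induced. We refer to this construction as {\em concatenation}.

{\em One shear layer.} For a smooth function $g$ on $\R$ and $i\ne j$, let $E_{ij}(g)$ be the map of $\R^3$ that adds $g(z_j)$ to $z_i$. Consider $\psi = y-\beta(x)$, where $\beta\in C_c^\infty(X,\infty)$ and $X$ is large. The equations of motion are $\ddot x=1$ and $\ddot y=\beta'(x)$, so $x=z_1+\frac12t^2$. Across the layer, the quantities (\ref{parameter}) change by
$$
\Delta z_1=0, \qquad \Delta z_2 = -\int\beta'(x)\,\dot x\,dt = 0,
$$
and
\begin{equation}
\label{kick}
\Delta z_3 = \int\frac{\beta'(x)\,dx}{(2(x-z_1))^{1/2}} = \int\frac{\beta(x)\,dx}{(2(x-z_1))^{3/2}} .
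\end{equation}
The functions of $z_1$ given by (\ref{kick}) are dense in $C^\infty(I)$ for every compact interval $I\subset(-\infty,X)$. Indeed, let $\beta$ approach derivatives of the Dirac mass at a point $x_0>X$. This shows that their closure contains $(x_0-z_1)^{-3/2}$ times every polynomial in $(x_0-z_1)^{-1}$, and the Weierstrass theorem applies.

The linear map $(x,y)\mapsto(x+ay,y)$ preserves area and the function $y$. It sends $\gamma_z(t)$ to $\gamma_{C_a(z)}(t+az_3)$, where
$$
C_a(z) = \left(z_1+az_2-\tfrac12a^2z_3^2,\ z_2-az_3^2,\ z_3\right), \qquad C_a^{-1}=C_{-a}.
$$
Therefore the oblique layers $\psi = y-\beta(x+ay)$ approximate on $Q$ every map
\begin{equation}
\label{generators}
C_a^{-1}\circ E_{31}(g)\circ C_a, \qquad a\in\R,\quad g\in C^\infty(\R).
\end{equation}
For large $X$, the half-plane $x+ay\ge X$ misses $D_R$, and $x+ay$ increases along a solution once it enters this half-plane. This gives condition (a).

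The solutions $q_z$, $z\in Q$, cross only a bounded part of the layer. Let $\Phi$ be the time-one map of the vector field $\chi(q)\beta(x+ay)(a,-1)$, where $\chi\in C_c^\infty(\R^2)$ equals one on a sufficiently large disc. Then $y\circ\Phi$ is a deflector that agrees with $\psi$ near these solutions. Hence the maps (\ref{generators}) are realizable. This family is closed under inversion, so the whole group $\mathfrak G$ that it generates is realizable.

{\em The group $\mathfrak G$ contains all shears.} Taking a constant $g=c$ in (\ref{generators}) and composing with $E_{31}(-c)$ gives the map
$$
z\mapsto z+(2cz_3+c^2)\left(-\tfrac12a^2,\ a,\ 0\right).
$$
Compose it with the inverse of the same map for $-c$, and take $a=\pm1$. It follows that $\mathfrak G$ contains $E_{13}(g)$ and $E_{23}(g)$ for linear $g$. Together with $E_{31}$, this gives $SL_2(\R)$ acting on $(z_1,z_3)$. Conjugating by a quarter turn in this plane, we obtain $E_{13}(g)$ for all $g$ and $E_{21}(g)$ for linear $g$. Hence $\mathfrak G$ also contains
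$$
E_{23}(g) = E_{13}(-g)\circ E_{21}(\id)\circ E_{13}(g)\circ E_{21}(-\id)
$$
for all $g$.

In particular, $U(z) = (z_1+\frac12z_3^2,\ z_2-z_3^2,\ z_3)$ belongs to $\mathfrak G$. Since $C_1 = E_{12}(\id)\circ U$, the element $U\circ C_1^{-1}\circ E_{31}(g)\circ C_1\circ U^{-1}$ of $\mathfrak G$ adds $g(z_1+z_2)$ to $z_3$. This yields $E_{32}(g)$ for linear $g$. The linear maps of types $E_{13},E_{31},E_{23},E_{32}$ generate $SL_3(\R)$. Conjugating $E_{31}(g)$ by this group, we obtain all shears
\begin{equation}
\label{shears}
z\mapsto z+g(k\cdot z)\,b, \qquad k,b\in\R^3,\quad k\cdot b=0 .
\end{equation}

{\em Approximation by shears.} Let $G$ have Jacobian one. After composing with an affine element of $\mathfrak G$, we may assume that $G(0)=0$ and $DG(0)=I$. The isotopy $G_s(z) = G(sz)/s$, $0\le s\le1$, joins the identity to $G$. It is generated by a divergence-free field, which we write as the curl of a potential depending smoothly on $s$.

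Cut off the potential outside a ball that contains all $G_s(Q)$ in its interior, extend it periodically, and truncate its Fourier series. This approximates $G$ in $C^\infty(Q)$ by the time-one map of a finite sum of fields $a_k(s)\cos(k\cdot z)$ and $b_k(s)\sin(k\cdot z)$ with $a_k,b_k\perp k$. For fixed $s$, the flow of each summand consists of shears (\ref{shears}). The Lie--Trotter products of these flows converge to the time-one map. The convergence holds in every $C^m(Q)$, because the splitting scheme is also a consistent one-step method for the variational equations up to order $m$. Thus $G$ is a limit of elements of $\mathfrak G$.
\end{proof}

\section{Construction of the trap}
\label{sec-trap}

The field $H$ has three parts. A core near the origin sends trajectories from an $\mathcal R$-invariant section $\Sigma$ out along parabolas. A distant mirror brings parabolas to a second $\mathcal R$-invariant section $\hat\Sigma$. A deflector between them makes the transition map from $\Sigma$ to $\hat\Sigma$ close to (\ref{twist}). On both sections we use coordinates in which $\mathcal R$ acts as
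$$
\rho(\zeta_1,\zeta_2,\zeta_3) := (\zeta_1,\zeta_2,-\zeta_3).
$$

\subsection{Step 1: The core and a monotone momentum}

The Lipschitz function
$$
\operatorname{sgn}(y)\,\min\big\{|y|,\ (|x|+2|y|-1)_+\big\}
$$
vanishes for $|x|+2|y|\le1$ and equals $y$ for $|x|+|y|\ge1$. Almost everywhere, its gradient is $(0,0)$, $(0,1)$ or $(\pm1,2)$. Let $\psi_1$ be its convolution with an even nonnegative mollifier supported in $D_{1/10}$, and put
$$
\psi_s := (1-s)\,y+s\,\psi_1, \qquad 0\le s\le1 .
$$
Then $\psi_1=0$ near the origin, $\psi_s=y$ outside $D_{3/2}$, and
\begin{equation}
\label{cone}
2|\partial_x\psi_s|\le\partial_y\psi_s, \qquad \partial_y\psi_s\ge1-s .
\end{equation}

Let $\phi(q) = e^{x+2}+\frac14y^2$, and consider the momentum
$$
P := \frac{d}{dt}\phi(q) = e^{x+2}\dot x+\tfrac12y\dot y .
$$
We have $\frac12|y|\le1\le e^{x+2}$ on $D_2$, and $\partial_x\psi_s=0$ outside $D_2$. Hence (\ref{cone}) gives, along solutions for $\psi_s$,
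\begin{equation}
\label{monotone}
\begin{split}
\dot P &= e^{x+2}\dot x^2+\tfrac12\dot y^2+e^{x+2}\partial_y\psi_s-\tfrac12y\,\partial_x\psi_s\\
&\ge \tfrac12\dot y^2+\tfrac12e^{x+2}\partial_y\psi_s\ \ge\ 0 .
\end{split}
\end{equation}

The hypersurface $\Sigma := \{P=0\}$ is $\mathcal R$-invariant and is a graph over the variables $(x,y,\dot y)$. Let $w_s(x,y,\dot y)$ be the restriction of $e^{-x-2}\dot P$ to $\Sigma$. It is even in $\dot y$. Define
$$
\Xi_s(x,y,\dot y) := \left(x,\ y,\ \int_0^{\dot y}w_s(x,y,u)\,du\right).
$$
By (\ref{monotone}), $\Xi_s$ is a bijection from $\Sigma$ to $\R^3$, and $\Xi_s\circ\mathcal R=\rho\circ\Xi_s$. It is a diffeomorphism for $s<1$. For $s=1$, it is a diffeomorphism over the complement of the disc
$$
Z := \{\zeta\in\R^3:\ \zeta_3=0,\ \zeta_1^2+\zeta_2^2\le4\}.
$$
From now on we identify $\Sigma$ with $\R^3$ by means of $\Xi_1$.

\begin{lemma}
\label{lem-core}
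The solution for $\psi_1$ that starts at $\zeta\in\Sigma\setminus Z$ satisfies $\dot P>0$ at $t=0$ and $P>0$ for all $t>0$. It eventually runs along a parabola $\gamma_{\Theta(\zeta)}$, after a time that is locally bounded in $\zeta$, and the map $\Theta$ is smooth. Moreover, there are diffeomorphisms $\Theta_s$ of $\R^3$, $0\le s<1$, with Jacobian one such that
$$
\Theta_s^{-1}\circ\Theta\to\id \quad \mbox{as } s\to1
$$
in $C^\infty$ on compact subsets of $\R^3\setminus Z$.
\end{lemma}

\begin{proof}
Suppose that $s<1$ or $\zeta\notin Z$, and consider the solution for $\psi_s$ that starts at $\Xi_s^{-1}(\zeta)$. It is global, since the force is bounded. By (\ref{monotone}), $\dot P(0)>0$ and $P$ is nondecreasing. Thus $\phi(q(t))$ increases to infinity. Once it exceeds $\max_{D_2}\phi$, the solution stays in the uniform field and runs along a parabola, whose parameter we call $\Theta_s(\zeta)$. Locally in $(s,\zeta)$, this parameter is given by (\ref{parameter}) at a fixed time, so it is smooth in $(s,\zeta)$. We set $\Theta:=\Theta_1$.

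The phase flow preserves the volume form
$$
d\dot x\wedge dx\wedge dy\wedge d\dot y = e^{-x-2}\,dP\wedge dx\wedge dy\wedge d\dot y,
$$
and hence also its contraction with the phase vector field. On $\Sigma$, this contraction is $w_s\,dx\wedge dy\wedge d\dot y$, the pullback of the standard volume by $\Xi_s$. In the uniform field it is $dz_1\wedge dz_2\wedge dz_3$. Therefore $\Theta_s$ has Jacobian one.

For $s<1$, every solution satisfies $\ddot x\ge1-s$. Hence $\phi(q(t))$ is strictly convex and tends to infinity as $t\to\pm\infty$, so every trajectory meets $\Sigma$ exactly once. The far outgoing part of each parabola belongs to exactly one trajectory. Thus $\Theta_s$ is bijective, and it is a diffeomorphism.

Finally, apply the implicit function theorem to $\Theta_s(\zeta')=\Theta(\zeta)$ at $s=1$ and $\zeta'=\zeta\notin Z$. It gives a smooth local solution $\zeta'(s,\zeta)$ with $\zeta'(1,\zeta)=\zeta$. For $s<1$, this solution must equal $\Theta_s^{-1}(\Theta(\zeta))$.
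\end{proof}

\subsection{Step 2: The mirror}

The mirror must lie beyond the deflector, whose size is not known in advance. We therefore need mirrors at arbitrarily large distances whose transition maps have a limit.

\begin{lemma}
\label{lem-mirror}
There exist a diffeomorphism $N$ of $\R^3$ with Jacobian one and, for each $\lambda\ge1$, a diffeomorphism $\Phi_\lambda$ of $\R^2$ and affine coordinates on $\hat\Sigma:=\{\dot y=0\}$ in which $\mathcal R$ acts as $\rho$, with the following property. Let $Q$ be a closed ball and $R\ge R(Q)$. For large $\lambda$, the map $\Phi_\lambda$ is the identity near $D_R$. The solution $q_z$, $z\in Q$, for $y\circ\Phi_\lambda$ leaves $D_R$ and, without having returned, crosses $\hat\Sigma$ transversally at a point $N_\lambda(z)$. The crossing time is smooth in $z$, and $N_\lambda\to N$ in $C^\infty(Q)$ as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
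We first construct one mirror, and then dilate it. Let $\chi$ be smooth, with $\chi(x)=1$ for $x\le1$ and $\chi(x)=0$ for $x\ge2$. Let $b\in C_c^\infty(1,2)$ be nonnegative and nonzero. For a large number $\mu$, set
$$
\ell(x) := \int_x^2(\chi+\mu b), \qquad \eta := y+\ell(x).
$$
Given a smooth function $m$, define
$$
\Phi(x,y) := \big(x+m(\eta),\ x+\eta-\ell(0)+m(\eta)\big), \qquad \psi:=y\circ\Phi .
$$
The difference of the components of $\Phi$ determines $\eta$, so $\Phi$ is a diffeomorphism. It is the identity where $x\le1$ and $m(\eta)=0$. The force is
\begin{equation}
\label{mirror-force}
\begin{cases}
\big(1,\ \chi(x)-1+\mu b(x)\big) & \mbox{where } m'(\eta)=0,\\
\big(1+m'(y),\ -1\big) & \mbox{where } x\ge2 .
\end{cases}
\end{equation}

First let $m=0$, and follow the solution $q_0$ that starts at rest at the origin. Then $x=\frac12t^2$. On $[0,2]$ we have $y,\eta=\mathcal O(\mu)$, and $\dot y(2)/\mu$ tends to a positive limit as $\mu\to\infty$. For $t\ge2$,
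$$
y = h-\tfrac12(t_*-t)^2, \qquad t_* := 2+\dot y(2), \qquad h := y(2)+\tfrac12\dot y(2)^2 .
$$
Thus $t_*$ has order $\mu$ and $h$ has order $\mu^2$. For large $\mu$, we have $t_*>3$ and $\eta<h-1$ on $[0,2]$.

The functions $1$ and $u^{-2}$ are linearly independent. Using two fixed test functions dual to them, we find $k\in C_c^\infty(0,1)$ with
\begin{equation}
\label{moments}
\int_0^1k\,du=-t_*, \qquad \int_0^1\frac{k}{u^2}\,du=\frac1{t_*}, \qquad \|k\|_{L^\infty}=\mathcal O(t_*).
\end{equation}
Now define $m$ by requiring that $m=0$ on $(-\infty,h-\frac12]$, that $m'(h-\frac12u^2)=k(u)$ for $0<u<1$, and that $m'=0$ on $[h,\infty)$. This does not change $q_0$ for $0\le t\le t_*-1$. On $[t_*-1,t_*]$, as long as $x>2$, the function $y$ is unchanged and $\ddot x=1+k(t_*-t)$. Hence $x=\frac12t^2+\mathcal O(t_*)$, and the inequality $x>2$ persists if $\mu$ is large. We fix such a $\mu$. By the first condition in (\ref{moments}), $\dot q_0(t_*)=0$.

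Since $\ddot y(t_*)=-1$, the flow is transversal to $\hat\Sigma$ at this point. It is also transversal to the initial section $\{\dot x=0\}$, which has the coordinates $z$. So the transition map $\Pi$ along $q_0$ is a local diffeomorphism near $z=0$. We write $\Pi=(\Pi_1,\Pi_2,\Pi_3)$, where $\Pi_3=\dot x$ and $(\Pi_1,\Pi_2)$ are affine coordinates of the position, centered at $q_0(t_*)$.

For $z=(0,0,\nu)$ with small $\nu$, formula (\ref{mirror-force}) shows that $y(t)$ is increased by $\nu t$. The crossing then occurs at time $t_*+\nu$ and height $h+\nu t_*+\frac12\nu^2$. Therefore
$$
\Pi_3(0,0,\nu) = t_*+\nu+\int_0^1\frac{u\,k(u)\,du}{(u^2+2\nu t_*+\nu^2)^{1/2}},
$$
and the second condition in (\ref{moments}) gives $\partial_3\Pi_3(0)=0$. We choose the affine coordinates of the position so that also $\partial_3\Pi_1(0)=0$ and $\det D\Pi(0)=1$.

Set $\Phi_\lambda(q):=\lambda^2\Phi(q/\lambda^2)$. The solutions for $y\circ\Phi_\lambda$ are $\lambda^2q(t/\lambda)$, where $q$ is a solution for $\psi$. Under this dilation, $z$ becomes $(\lambda^2z_1,\lambda^2z_2,\lambda z_3)$. Transport the coordinates on $\hat\Sigma$ by the dilation, and multiply them by $\lambda^2$, $\lambda$, $\lambda^2$ respectively. The transition map becomes
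$$
N_\lambda(z) = (\lambda^2\Pi_1,\ \lambda\Pi_2,\ \lambda^2\Pi_3)\left(\frac{z_1}{\lambda^2},\frac{z_2}{\lambda^2},\frac{z_3}{\lambda}\right).
$$
Since $\partial_3\Pi_1(0)=\partial_3\Pi_3(0)=0$, Taylor's formula shows that $N_\lambda$ converges in $C^\infty(Q)$ to a map
$$
N(z) = \big(l_1(z_1,z_2)+a_1z_3^2,\ \ a_2z_3,\ \ l_3(z_1,z_2)+a_3z_3^2\big)
$$
with linear forms $l_1,l_3$. We have $\det DN(0)=1$, so $a_2\neq0$ and $l_1,l_3$ are independent. Hence $N$ is a diffeomorphism with constant Jacobian one.

The map $\Phi$ is the identity near the segment $[0,\frac12]\times\{0\}$. Thus, for large $\lambda$, the map $\Phi_\lambda$ is the identity near $D_R$, and $q_z=\gamma_z$ on $[0,\lambda]$. From time $\lambda$ until the crossing, $x\ge\frac14\lambda^2>R$.
\end{proof}

\subsection{Step 3: The transition map}

On $\R^3$, and hence on both sections, introduce toroidal coordinates by
$$
\zeta = \big((10+r\cos\varphi)\cos\theta-10,\ \ r\sin\varphi,\ \ (10+r\cos\varphi)\sin\theta\big)
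$$
for $0<r<10$. In these coordinates, $\rho$ is the reflection $\theta\mapsto-\theta$. The set $A$ becomes a toroidal shell, which is disjoint from $Z$ because $r\le2$ on $Z$. The map (\ref{twist}) extends to a diffeomorphism $W_0$ of $\R^3$ with Jacobian one: take $\theta\mapsto\theta+\sigma(r)$, where $\sigma\in C_c^\infty(2,6)$ and $\sigma(r)=\omega+r-4$ on $[3,5]$.

Consider the ray
$$
\Lambda := \{q=0,\ \dot x=0,\ \dot y\ge0\}\subset\Sigma .
$$
It corresponds to the half-axis $\zeta=(0,0,\zeta_3)$, $\zeta_3\ge0$, on which $r=(100+\zeta_3^2)^{1/2}-10$. Thus $K_0$ meets $\Lambda$ at exactly one point of $\T^2$, transversally in $\Sigma$. Fix $\epsilon>0$ so that the same is true of every $K$ with $\|K-K_0\|_{C^1}<\epsilon$. Let $\mathcal W$ be an open $C^\infty$ neighborhood of $W_0|_A$ on which Lemma \ref{lem-tori} holds with this $\epsilon$.

\begin{lemma}
\label{lem-transition}
There is a smooth stream function $\psi$ that equals $\psi_1$ on $D_2$, has no critical points outside $D_{3/2}$, and equals $y$ outside a compact set, with the following property. The solution starting at $\zeta\in A\subset\Sigma$ crosses $\hat\Sigma$ transversally at a smooth time $\tau(\zeta)>0$, and the transition map belongs to $\mathcal W$. For $0<t\le\tau(\zeta)$, the solution avoids the line $\Lambda\cup\mathcal R\Lambda$.
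\end{lemma}

\begin{proof}
We make three choices in order.

First, by Lemma \ref{lem-core}, fix $s<1$ such that $W_0\circ\Theta_s^{-1}\circ\Theta|_A\in\mathcal W$. Let $Q$ be a ball containing $\Theta(A)$. Choose a time after which all solutions for $\psi_1$ from $A$ run along their final parabolas with $\dot x\ge0$. Take $R\ge R(Q)$ so large that the interior of $D_R$ contains $D_2$ and all these solutions up to that time.

Second, the diffeomorphism $N^{-1}\circ W_0\circ\Theta_s^{-1}$ has Jacobian one. By Lemma \ref{lem-realizable}, some deflector $y\circ\Phi_{\rm d}$ outside $D_R$ induces a map $G$ on $Q$ so close to it that $N\circ G\circ\Theta|_A\in\mathcal W$.

Third, concatenate this deflector with the mirror of Lemma \ref{lem-mirror}, taking $\lambda$ so large that $N_\lambda\circ G\circ\Theta|_A\in\mathcal W$. We use on $\hat\Sigma$ the coordinates that belong to this $\lambda$.

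Put $\Phi=\Phi_\lambda\circ\Phi_{\rm d}$. Let $\psi=\psi_1$ on $D_R$ and $\psi=y\circ\Phi$ outside $D_{3/2}$. Both expressions equal $y$ on the overlap. The transition map is $N_\lambda\circ G\circ\Theta$. A solution from $A$ has $P>0$ for $t>0$ until it leaves $D_R$, and it does not return to $D_R$ up to the time $\tau(\zeta)$. Since $P=0$ and $q=0$ on $\Lambda\cup\mathcal R\Lambda$, it avoids this line.

It remains to make $\psi=y$ near infinity. As $\Phi$ is the identity near the origin, the maps $\Phi(\sigma q)/\sigma$, $0\le\sigma\le1$, form a smooth isotopy from the identity to $\Phi$. Cutting off its generating field far away gives a compactly supported diffeomorphism that agrees with $\Phi$ on any prescribed disc. We replace $\Phi$ by this diffeomorphism, choosing a disc whose interior contains $D_R$ and all the arcs above.
\end{proof}

\subsection{Proof of Theorem \ref{theorem-trap}}

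Let $H$ be the field of the stream function in Lemma \ref{lem-transition}. It vanishes near the origin. Its zeros lie in $D_{3/2}$, and its first component is nonnegative on $D_2$ by (\ref{cone}). Choose $\mathcal B=D_L\times D_V$ so large that $H-\e$ is supported in the interior of $D_L$ and all arcs in Lemma \ref{lem-transition} lie in the interior of $\mathcal B$. The substitution $q(t)\mapsto L^{-1}q(\sqrt L\,t)$ replaces $H(q)$ by $H(Lq)$, which satisfies (i). It therefore suffices to prove (ii) for the unscaled field, with $\mathcal B$ in place of $D_1\times D_V$.

The flow of $H$ is transversal to the sections at both ends of the arcs. Hence, for $f$ in a small neighborhood $\mathcal N$ of $H$ in $C^\infty(\mathcal B,\R^2)$, the arcs from $A$ to $\hat\Sigma$ persist inside $\mathcal B$, and their transition map $W$ belongs to $\mathcal W$. They still avoid $\Lambda\cup\mathcal R\Lambda$ for $t>0$. This follows from $\dot P>0$ on a short initial interval, and from compactness on the rest. They also keep a distance from $(0,0)$ that is bounded below uniformly in $f\in\mathcal N$.

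Let $f\in\mathcal N$ be even in $v$, and let $K$ and $\hat K$ be the symmetric tori in (\ref{tori}), regarded as maps into $\Sigma$ and $\hat\Sigma$. Their symmetry means that
$$
\mathcal R\circ K=K\circ J, \qquad \mathcal R\circ\hat K=\hat K\circ J .
$$
For $a\in\T^2$, the arc from $K(a)$ ends at $\hat K(Ta)$. Since $TJ=JT^{-1}$, the arc from $K(JT^2a)$ ends at $\hat K(JTa)$. By reversibility, the image of the latter arc under $\mathcal R$ is a trajectory from $\hat K(Ta)$ to $K(T^2a)$. Thus the solution from $K(a)$ arrives at $K(T^2a)$ after a positive time that is smooth in $a$.

The union $\mathcal M$ of these trajectories is a compact subset of the interior of $\mathcal B$, invariant in both directions of time. It is the image of a closed three-manifold, the mapping torus of $T^2$, under the smooth map defined by the flow.

Neither the arcs nor their images under $\mathcal R$ meet $\Lambda$, except at their ends on $K(\T^2)$. By the choice of $\epsilon$, exactly one point of the mapping torus is sent to $\Lambda$. The intersection is transversal in $\R^4$, since the flow is transversal to $\Sigma$.

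Suppose that $(0,0)$ could be joined to the exterior of $\mathcal B$ by a path that misses $\mathcal M$. The exterior is connected, so we could close the path by returning to $(0,0)$ along $\Lambda$. The resulting loop would have intersection number one modulo two with the map of the mapping torus. This is impossible, since every loop in $\R^4$ is contractible.

Therefore the component of $\R^4\setminus\mathcal M$ that contains $(0,0)$ has its closure in the interior of $\mathcal B$. It contains a ball about $(0,0)$ whose radius does not depend on $f$. A solution that starts in this component cannot reach the invariant set $\mathcal M$, so it is global and remains in $\mathcal B$. This proves (ii). \qed

\section{Stability of the isolated equilibrium}
\label{sec-stability}

We now add up dilated copies of the trap. At the scale of any one copy, all the smaller copies together form a small perturbation, to which Theorem \ref{theorem-trap} applies.

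\subsection{Step 1: Nested traps}

Fix $1<\kappa'<\kappa$. Replace $H$ by its convolution with a nonnegative compactly supported mollifier of Gevrey order $\kappa'$. If the support is small, the new field $H$ is divergence-free, lies in $\mathcal N$, and still satisfies (i). The field $h:=H-\e$ vanishes for $|q|\ge1$ and equals $-\e$ on $D_\delta$. Since $\kappa'<\kappa$, every dilate of $h$ has finite norm $\|\cdot\|_\kappa$.

There is $\epsilon_*\in(0,1)$ such that
\begin{equation}
\label{no-zeros}
(1-\epsilon)H(q)+\epsilon\,\e\neq0 \quad \mbox{for all } q\in\R^2,\ 0<\epsilon\le\epsilon_* .
\end{equation}
Indeed, near the zero set of $H$ the first component is at least $\epsilon$, and elsewhere $|H|$ is bounded away from zero.

Choose numbers $\epsilon_i\in(0,\epsilon_*]$, $i\ge1$, so small that
\begin{equation}
\label{amplitudes}
\epsilon_i\,\max_{0\le l\le i}\|h(\cdot/\delta^l)\|_\kappa\le2^{-i}.
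\end{equation}
Put $c_0=1$ and $c_i=\epsilon_1\cdots\epsilon_i$, and define
\begin{equation}
\label{field}
F(q) := \e+\sum_{i=0}^\infty(c_i-c_{i+1})\,h(q/\delta^i).
\end{equation}
By (\ref{amplitudes}), the series converges in the norm $\|\cdot\|_\kappa$. Its sum is divergence-free and equals $\e$ for $|q|\ge1$. At the origin the series telescopes, and $F(0)=0$.

\subsection{Step 2: Rescaled fields}

For $\xi\in D_1$, let $F_j(\xi):=c_j^{-1}F(\delta^j\xi)$. In the terms of (\ref{field}) with $i<j$ we have $h=-\e$. Therefore
\begin{equation}
\label{rescaled}
F_j(\xi) = (1-\epsilon_{j+1})H(\xi)+\epsilon_{j+1}\e+\sum_{i>j}\frac{c_i-c_{i+1}}{c_j}\,h(\xi/\delta^{i-j}).
\end{equation}
The last sum vanishes for $\delta\le|\xi|\le1$. By (\ref{no-zeros}), $F$ has no zeros in the annulus $\delta^{j+1}\le|q|\le\delta^j$. Hence the origin is its only zero.

For $i>j$ we have $c_i/c_j\le\epsilon_i$. By (\ref{amplitudes}), the right-hand side of (\ref{rescaled}) differs from $H$ by at most $2^{1-j}$ in the norm $\|\cdot\|_\kappa$. In particular,
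\begin{equation}
\label{convergence}
F_j\to H \quad \mbox{in } C^\infty(D_1) \quad \mbox{as } j\to\infty .
\end{equation}

\subsection{Proof of Theorem \ref{theorem-main}}

Only stability remains to be shown. Substitute $q=\delta^j\xi$ and $t=(\delta^j/c_j)^{1/2}\tau$ in (\ref{newton}). With primes for derivatives in $\tau$, we obtain
$$
\xi'' = F_j(\xi)-\delta^j\,\Gamma(\delta^j\xi)(\xi',\xi'),
$$
where $\Gamma(q)(v,v)$ denotes the quadratic term in (\ref{newton}). The right-hand side is even in $\xi'$. By (\ref{convergence}), it tends to $H$ in $C^\infty(D_1\times D_V)$, so it lies in $\mathcal N$ for all large $j$. For each such $j$, Theorem \ref{theorem-trap} shows that
$$
\frac{|q(0)|}{\delta^j}+\frac{|\dot q(0)|}{(c_j\delta^j)^{1/2}}<\epsilon_0
$$
implies
$$
|q(t)|\le\delta^j, \qquad |\dot q(t)|\le V(c_j\delta^j)^{1/2}, \qquad t\in\R .
$$
Both bounds tend to zero as $j\to\infty$, so the origin is stable. \qed

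\subsection{Proof of Corollary \ref{corollary-main}}

For (a), take local coordinates centered at the given point, and replace $y$ by $\int_0^y\sqrt{\det g(x,u)}\,du$. In the new coordinates $\det g=1$. Hence the field $F$ of Theorem \ref{theorem-main} is solenoidal for $g$, and that theorem gives stability.

For (b), take the field $(F(q_1),\dots,F(q_{n/2}))$ on $(\R^2)^{n/2}$.

For (c), use cylindrical coordinates with radius $1+x$ and height $y$. Let the radial and vertical components of the force be $(1+x)^{-1}F(x,y)$, and let its azimuthal component vanish. This force is solenoidal, and its zero set is $S$. The angular momentum $L$ about the axis is conserved, and $q=(x,y)$ satisfies
$$
\ddot q = (1+x)^{-1}F(q)+L^2(1+x)^{-3}\,\e .
$$
After the rescaling above, the right-hand side lies in $\mathcal N$ if $j$ is large and $|L|$ is small in terms of $j$. Since $\epsilon_0$ does not depend on $f\in\mathcal N$, the same bounds on $q$ and $\dot q$ hold uniformly for these $L$. The azimuthal velocity $L/(1+x)$ is small as well. \qed

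\section{Conclusion}
\label{sec-conclusion}

For smooth forces, the condition $\operatorname{div}F=0$ does not make an isolated equilibrium unstable, so potentiality cannot be dropped from Earnshaw's theorem. In the field (\ref{field}), the flux through every circle about the origin is zero. Nevertheless, the origin of the phase space is enclosed by arbitrarily small invariant hypersurfaces, each filled by two-tori with a common rotation number.

Two cases of Kozlov's conjecture are not settled here. The first is that of real-analytic fields, for which a nested construction with vanishing Taylor series is unavailable. The second is that of odd dimensions $n\ge3$. With $n$ degrees of freedom, a one-parameter family of $n$-tori has dimension $n+1$, and it is a hypersurface of the phase space only when $n=2$. This is why in $\R^3$ the method gives a stable circle of equilibria and not a stable point.

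\end{document}
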